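\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}
\title{{\bf Threshold Summation Monte Carlo Method for Potts Models:
All Temperatures in Polynomial Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Fortuin-Kasteleyn (FK) representation \cite{FK} has been used to
simulate Potts models for four decades \cite{Sweeny,SW}, yet few of the
resulting algorithms have a proven cost near the phase transition.
Wang, Kozan, and Swendsen \cite{WKS}, extending work of Newman and Ziff
\cite{NZ}, introduced binary tree summation. Its sweeps are independent,
take $O(N^2)$ operations on $N$ sites, and need no tuning. One run
gives the thermodynamics at every temperature. The number of sweeps
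required was not bounded, and Wang \cite{Wang} later asked for a method
that combines uncorrelated sweeps with importance sampling. We give such
a method here and prove that its \emph{total} cost is polynomial in $N$
on the periodic square lattice, for every real $1\le q\le4$. We also
prove that binary tree summation needs exponentially many sweeps.

The main new ingredient is a polynomial bound, uniform in temperature,
on the mixing time of the FK heat-bath dynamics. Blanca and Sinclair
\cite{BS} proved rapid mixing at each fixed noncritical temperature and
left the critical point open. Polynomial bounds there are known for
$q=2$ \cite{LS,GJ} and $q=3$ \cite{GL1}. For $q=4$ and for noninteger
$q\in(1,4)$, the best bound we are aware of on an $L\times L$ lattice is
$L^{O(\log L)}$, due to Gheissari and Lubetzky \cite{GL1,GL2}. We reduce
it to $L^{O(1)}$. Other polynomial algorithms cover $q\le1$ \cite{ALOV}
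or sufficiently large $q$ \cite{BCHPT}.

Take the $L\times L$ torus, $L\ge5$, with $N=L^2$ sites and $M=2N$ bonds.
For the energy $-J\sum_{\langle i,j\rangle}\delta_{\sigma_i,\sigma_j}$,
put $p=1-e^{-J/(k_BT)}$. A set $\Gamma$ of occupied bonds with
$N_c(\Gamma)$ clusters has FK probability
\begin{equation}
 P_p(\Gamma)=Z(p)^{-1}p^{|\Gamma|}(1-p)^{M-|\Gamma|}q^{N_c(\Gamma)} .
\end{equation}
As in \cite{WKS}, the quantities to be computed are
\begin{equation}
 c_b=\sum_{|\Gamma|=b}q^{N_c(\Gamma)},\qquad
 Q_b=\frac1{c_b}\sum_{|\Gamma|=b}q^{N_c(\Gamma)}Q(\Gamma),
\end{equation}
where $Q$ is an observable. They determine, for all $p$,
\begin{equation}\label{resum}
 Z(p)=\sum_b p^b(1-p)^{M-b}c_b,\qquad
 Q(p)=\frac1{Z(p)}\sum_b p^b(1-p)^{M-b}c_bQ_b .
\end{equation}

We use the following standard facts for $q\ge1$ \cite{Grimmett}. Given
all other bonds, a bond is occupied with probability $p$ if they connect
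its ends, and with probability $\hat p=p/(p+q(1-p))\le p$ otherwise.
Fixing some bonds leaves the FK measure of the graph in which the
occupied ones are contracted and the vacant ones deleted. This measure
satisfies the FKG inequality. It increases stochastically with $p$ and
with the connections that the fixed bonds provide, a property we call
monotonicity. Constants depend only on $q$ unless indicated otherwise.

\section{The Cost of Binary Tree Summation}

Call a vacant bond type-0 if its ends are in one cluster and type-1
otherwise, and let $n_0$ and $n_1$ count the two types. A sweep of
\cite{WKS} adds uniformly chosen type-1 bonds to the empty lattice until
one cluster remains. Let $\Sigma$ be this merge sequence. The weight
$w(b,i)$ sums over the ways of interleaving the first $i$ merges with
$b-i$ type-0 steps, with a factor $n_1/q$ or $n_0$ for each step. The
sweep estimates $c_b$ by $q^N\sum_iw(b,i)/b!$.

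\begin{proposition}\label{slow}
For each $q>1$ there are $p\in(0,1)$ and $a>0$ such that the estimate
$\hat Z(p)$ from at most $e^{aN}$ of these sweeps satisfies
$\hat Z(p)/Z(p)\to0$ in probability as $L\to\infty$.
\end{proposition}

\begin{proof}
Give the bonds independent uniform labels in $[0,1]$ and add them in
increasing order. The merging bonds have the law of $\Sigma$. Given
$\Sigma$, step $b+1$ is of type 0 or 1 with probability $n_0/(M-b)$ or
$n_1/(M-b)$. Hence $q^iw(b,i)(M-b)!/M!$ is the conditional probability of
$i$ merges in $b$ steps. One sweep therefore estimates $Z(p)$ by
$\E[q^{N_c(\omega)}\mid\Sigma]$, where $\omega$ is the set of bonds with
labels at most $p$.

For a partition into clusters let $\nu=(\nu_1,\nu_4)$, where $N\nu_1$
counts isolated sites and $N\nu_4$ counts clusters made of the four
corners of a plaquette. In percolation with density $u$ the mean is
\[
 \bar\nu(u)=\bigl((1-u)^4,\;[4u^3(1-u)+u^4](1-u)^8\bigr).
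\]
The measure $P_p$ is percolation with density $u=\hat p$, reweighted by a
factor $q$ per independent cycle. Let $Y(G)$ be the percolation mean of
this weight on a subgraph $G$. Adding a bond to $G$ multiplies $Y$ by
$1+u(q-1)\pi$, where $\pi$ is the FK probability in $G$ that its ends are
connected. Domination by percolation with density $p\le qu$ gives
$\pi=O(u^3)$ for small $u$, uniformly in $G$ and $L$. Removing one or four
sites thus changes $Y$ by a factor $1+O(u^4)$. The mean $\nu^*$ of $\nu$
under $P_p$ therefore satisfies
\[
 \nu_1^*=\bar\nu_1(u)+O(u^4),\qquad
 \nu_4^*=\bar\nu_4(u)+(q-1)u^4+O(u^5).
\]
If $|\bar\nu_1(u')-\nu_1^*|\le u^5$, then $u'=u+O(u^4)$ and
$\bar\nu_4(u')=\bar\nu_4(u)+O(u^6)$. So for a small fixed $p$, the point
$\nu^*$ is at distance at least $u^5$ from the whole curve $\bar\nu$.

Let $A$ be the event that some partition along $\Sigma$ has $\nu$ within
$u^5/2$ of $\nu^*$. The first $b$ bonds have the law of percolation with
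density $b/M$, conditioned on an event of probability at least $1/(M+1)$.
One bond changes $N\nu_1$ and $N\nu_4$ by at most 2. The bounded
differences inequality and a sum over $b$ give
$\Pr(A)\le e^{-2aN}$ for some $a>0$ and large $L$. With probability
tending to one, $A$ occurs in none of the sweeps.

Under $P_p$, local events at distance $d$ have covariance $O((3p)^d)$, by
the disagreement coupling recalled in Lemma~\ref{cut}. So $\nu$
concentrates at $\nu^*$, and
\[
 \E[q^{N_c(\omega)};A^c]\le Z(p)\,P_p(|\nu-\nu^*|>u^5/2)=o(Z(p)).
\]
Markov's inequality completes the proof.
\end{proof}

\section{Threshold Summation Method}

The failure arises because the bonds are ordered as in percolation. We
shall order them according to the FK measure. Give each bond a threshold
$h_e\in[0,1]$ and put $\Gamma(p)=\{e:h_e\le p\}$. One update consists of
three steps.
\begin{enumerate}
\item Choose a bond $e$ and a number $U\in[0,1]$ uniformly. Put
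 $U'=qU/(1+(q-1)U)$.
\item Find the least $p$ at which $\Gamma(p)\setminus\{e\}$ connects the
 ends of $e$, and call it $m_e$.
\item Replace $h_e$ by $\min\bigl(U',\max(U,m_e)\bigr)$.
\end{enumerate}
The inequality $U'\le p$ is equivalent to $U\le\hat p$. Hence
$\Gamma(p)$ undergoes a heat-bath update for $P_p$, for all $p$ at once.
The update also preserves the order of threshold arrays.

A \emph{sweep} applies the same updates to the arrays $h\equiv0$ and
$h\equiv1$, from time $-t$ to time $0$. It doubles $t$, keeping the
updates already drawn, until the two arrays agree at time $0$. This is
coupling from the past, so in the output $\Gamma(p)$ has exactly the law
$P_p$ for every $p$. The simultaneous dynamics is due to Grimmett
\cite{Grimmett95}, and its use for exact ``omnithermal'' sampling to Propp
and Wilson \cite{PW}. We add the following estimator, and bounds on its
variance and on the length of a sweep.

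Sort the output as $h_{(1)}\le\dots\le h_{(M)}$, and set $h_{(0)}=0$ and
$h_{(M+1)}=1$. Let $\Gamma_b$ consist of the first $b$ bonds, and give it
the weight $W_b=h_{(b+1)}-h_{(b)}$. This is the length of the set of $p$
with $|\Gamma(p)|=b$. Averaging over sweeps, we find
\begin{equation}\label{est}
 \langle W_b\rangle=\int_0^1P_p(|\Gamma|=b)\,dp,\qquad
 \langle W_b\,Q(\Gamma_b)\rangle=\langle W_b\rangle\,Q_b .
\end{equation}
We estimate $Q_b$ by the ratio of the two sample means. At $b=M$ there is
only one configuration, which we evaluate directly. The $c_b$ follow from
the identity of \cite{WKS,Wang}, obtained by adding a vacant bond in all
possible ways:
\begin{equation}\label{ratio}
 c_0=q^N,\qquad \frac{c_{b+1}}{c_b}=\frac{M-b}{b+1}\,Q_b^+,\qquad
 Q^+=\frac{n_0+n_1/q}{M-b}\in[1/q,1].
\end{equation}

\section{Implementation}

To find $m_e$, insert the other bonds in order of threshold into a
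union-find structure until the ends of $e$ are joined. An update thus
takes $O(N\log N)$ operations. At the end of a sweep, one more insertion
pass generates the $\Gamma_b$, and $n_0$ and $n_1$ can be counted directly
in $O(N^2)$ operations in all. We count an arithmetic operation, a
comparison, or a uniform random number as one operation.

\section{The Length of a Sweep}

Throughout this section $1\le q\le4$.

\begin{theorem}\label{mix}
There is an integer $z=z(q)$ such that, for all $L$ and all $p\in(0,1)$,
the coupled heat-bath chains started from the empty and the full lattice
agree after $\tau=L^z$ updates with probability at least $1/2$.
\end{theorem}

We use a two-block recursion, as in \cite{Martinelli,LS}. The obstacle,
identified in \cite{BS,GL2}, is that frozen clusters outside a block
connect distant parts of its boundary. In \cite{GL2} these connections
are altered at the price of a power of $L$ on each of $\log L$ scales.
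We let the frozen bonds choose where the separating curve crosses the
boundary. The price per scale is then random, but all its moments are
bounded.

We write $\E$ and $\Var$ for mean and variance under $P_p$. A subscript
$B$ means that all bonds outside the set $B$ are held fixed. Until the
last step of Proposition~\ref{nash} we assume
$p\le p_c=\sqrt q/(1+\sqrt q)$.

\subsection{Crossing clusters}

Regard bonds as unit segments in the continuous torus, with the maximum
norm. Let $\Lambda(x,\rho)$ be the closed box with center $x$ and radius
$\rho$. For $1\le\rho\le L/64$, its \emph{support} is the set of bonds
contained in $\Lambda(x,3\rho)$. Among the clusters formed by the occupied
bonds of the support, call \emph{crossing} those that meet
$\Lambda(x,\rho)$ and leave $\Lambda(x,2\rho)$. Let $K$ be their number.
The event $K=0$ is decreasing.

Our one input from the critical theory is due to Duminil-Copin,
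Sidoravicius, and Tassion \cite[Theorems 3 and 4, and the remark on
P5]{DST}. For $1\le q\le4$ and $p=p_c$, an $\alpha n\times n$ rectangle is
crossed horizontally with probability at least $c(\alpha,\epsilon)>0$,
whatever the boundary condition at distance $\epsilon n$. It follows that
for some $\kappa\in(0,1)$,
\begin{equation}\label{rsw}
 P_p(K=0\mid\text{bonds outside the support})\ge\kappa .
\end{equation}
Indeed, by monotonicity we may take $p=p_c$ and all outside bonds
occupied. Four dual crossings, combined by FKG, then give a dual circuit
between the two boxes. For bounded $\rho$ we instead use that each bond is
vacant with conditional probability at least $1-p_c$.

\begin{lemma}\label{poisson}
For every $\lambda\ge1$,
$\E[\lambda^K\mid\text{bonds outside the support}]\le e^{\lambda/\kappa}$.
\end{lemma}

\begin{proof}
Fix the outside bonds. Condition also on the event that certain given
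subgraphs are clusters of the support. This fixes the bonds of the
support that touch them. Two of the remaining sites can be connected by
fixed bonds only if both touch bonds outside the support. The law of the
remaining bonds therefore increases if we make all outside bonds occupied
and all fixed bonds of the support vacant. It increases again if we
release the latter. By (\ref{rsw}), a further crossing cluster exists
with probability at most $1-\kappa$.

Reveal the remaining clusters one at a time, in a fixed order of sites.
The same bound applies after each discovery, so the expected number of
further crossing clusters is at most $1/\kappa$. Summing over ordered
$j$-tuples of distinct crossing clusters gives
\[
 \E[K(K-1)\cdots(K-j)]\le\kappa^{-1}\E[K(K-1)\cdots(K-j+1)] .
\]
Thus $\E\binom Kj\le\kappa^{-j}/j!$. Now use
$\lambda^K=\sum_j\binom Kj(\lambda-1)^j$.
\end{proof}

\subsection{Separation by a few vertices}

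The mean conditional variance of $f$ given $\mathcal F$ is the minimum of
the mean of $(f-g)^2$ over $\mathcal F$-measurable $g$. So if a change of
measure has density between $\alpha$ and $\beta$, it multiplies every
variance and mean conditional variance by a factor between $\alpha$ and
$\beta$. We refer to this fact \cite{HS} as comparison.

\begin{lemma}\label{cut}
Let $\mu$ be the FK measure on a finite multigraph, $X$ and $Y$ disjoint
sets of bonds, and $S$ a set of at most $k$ vertices. Let $A$ be the event
that every occupied path from an endpoint of $X$ to an endpoint of $Y$
meets $S$. If $\mu(A\mid X\subset\Gamma)\ge\theta>0$, then for all $f$,
\[
 \Var_\mu f\le\frac{2q^{2k}}\theta\,
 \E_\mu\bigl[\Var_\mu(f\mid\Gamma\cap X)+\Var_\mu(f\mid\Gamma\cap Y)\bigr].
\]
\end{lemma}

\begin{proof}
Identify $S$ to a single vertex $g$ (an isolated one if $S$ is empty), and
let $\mu'$ be the new FK measure. Its density relative to $\mu$ varies by
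a factor of at most $q^k$. Hence
$\mu'(A\mid X\subset\Gamma)\ge\theta'=q^{-k}\theta$.

We use a disagreement coupling \cite{BM} of three copies of $\mu'$. The
top copy is conditioned on $X\subset\Gamma$, and the other two on
arbitrary states of $X$. Initially the endpoints of $X$ other than $g$
are \emph{reached}. Repeatedly reveal a bond touching a reached vertex,
using one uniform number for all three copies. If it is occupied in the
top copy, its other end becomes reached, unless that end is $g$.
Monotonicity keeps the top copy above the other two.

When the process stops, every bond from a reached vertex to an unreached
vertex other than $g$ is vacant in all copies. The unrevealed graph is
attached to the rest only at $g$. It has the same conditional law in all
copies, and we sample it identically. If the top copy is in $A$, no bond
of $Y$ has been revealed. So any two conditional laws of $\Gamma\cap Y$
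given $\Gamma\cap X$ are within $1-\theta'$ in total variation.

Let $\Pi_X$ and $\Pi_Y$ be the two conditional expectations, acting on
functions of mean zero in $L^2(\mu')$. The chain
$\Gamma\cap X\to\Gamma\cap Y\to\Gamma\cap X$ contracts total variation by
$1-\theta'$, so $\|\Pi_X\Pi_Y\|^2=\|\Pi_X\Pi_Y\Pi_X\|\le1-\theta'$.
Orthogonal projections satisfy $\|\Pi_X+\Pi_Y\|\le1+\|\Pi_X\Pi_Y\|$.
Therefore $(1-\Pi_X)+(1-\Pi_Y)\ge\theta'/2$, which is the claim for $\mu'$
with constant $2/\theta'$. Comparison costs another factor $q^k$.
\end{proof}

\subsection{Removing one cell}

Tile the torus with half-open square \emph{cells} of side
$r=2^{-j}L\ge64$, where $j\ge3$. Assign each bond to the cell containing
its midpoint. A \emph{block} $B$ is any union of cells, and bonds outside
it are \emph{frozen}. For a cell $\Delta$, let $\hat\Delta$ be the
$7\times7$ array of cells centered at $\Delta$. The two \emph{rings} of
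$\Delta$ are its 8 neighbors and the 24 boundary cells of $\hat\Delta$.
They are at distance $r$ from each other.

\begin{lemma}\label{ring}
For every $B$ and $\Delta$, and for either ring, there is a function
$R\ge1$ of the frozen bonds in that ring such that, for all $f$ and all
frozen configurations,
\begin{equation}\label{split}
 \Var_Bf\le R\;\E_B\bigl[\Var_{B\setminus\Delta}f
                        +\Var_{B\cap\hat\Delta}f\bigr].
\end{equation}
Moreover $\E[R^s\mid\text{bonds outside the ring}]\le C_s$ for every
$s\ge1$, where $C_s$ depends only on $q$ and $s$.
\end{lemma}

\begin{proof}
\emph{Gates.} Consider a side $I$ shared by two consecutive cells of the
ring. Put $\rho_\ell=2^{-\ell-4}r$, and let $\ell_*\ge0$ be the index with
$4\le\rho_{\ell_*}<8$. For $0\le\ell\le\ell_*$, divide the middle half of
$I$ into $2^\ell$ equal intervals. The boxes of radius $\rho_\ell$ at
their midpoints are the \emph{candidates} of level $\ell$. Their supports
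are disjoint and lie in the two cells.

For a candidate, let $\gamma$ be the probability of $K=0$ given the frozen
bonds of its support, with all bonds outside the support set to occupied.
Call the candidate \emph{good} if $\gamma\ge\kappa/2$. When the outside
bonds are occupied, $\gamma$ has mean at least $\kappa$ by (\ref{rsw}), so
the candidate is good with probability at least $\kappa/2$. Being good is
a decreasing event, so this bound holds for every outside configuration.

The \emph{gate} of $I$ is the first good candidate on the lowest level
below $\ell_*$ that has one. If there is none, the gate is the first
candidate of level $\ell_*$, and we call it \emph{forced}. If the level
$\ell_I$ of the gate is at least $\ell\ge1$, then no candidate of level
$\ell-1$ is good. Conditionally on the bonds outside the ring, therefore,
\begin{equation}\label{tail}
 P_p(\ell_I\ge\ell)\le(1-\kappa/2)^{\lfloor2^{\ell-1}\rfloor},
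 \qquad \ell\ge0 .
\end{equation}

\emph{Chains.} Let $x$ be the center of a candidate of level $\ell$, and
$y$ the center of either adjacent cell. Put $t_i=(3/4)^i$. The
\emph{chain} from $x$ to $y$ consists of the boxes
\[
 \Lambda\bigl(x+t_i(y-x),\,t_ir/8\bigr),\qquad i\ge0,\quad t_i>2^{-\ell-3}.
\]
There are at most $3(\ell+3)$ of them, with radii between
$\rho_\ell/4\ge1$ and $r/8$. Box $i$ covers the points $x+t(y-x)$ with
$t_{i+1}\le t\le t_i$, and the candidate covers those with
$0\le t\le2^{-\ell-3}$. By convexity, the support of box $i$ lies inside
the cell. Its points are at distances between $t_ir/8$ and $7t_ir/8$ from
$I$. Since $(4/3)^7>7$, boxes whose indices differ by at least 7 have
disjoint supports.

Let $k_x$ be the sum of $K$ over those boxes of the two chains of $x$ that
lie in frozen cells. Group the boxes by $i$ modulo 7. H\"older's
inequality and Lemma~\ref{poisson} give, again conditionally on the bonds
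outside the ring,
\begin{equation}\label{mgf}
 \E\lambda^{k_x}\le\exp\bigl((6\ell+18)\lambda^7/\kappa\bigr).
\end{equation}

\emph{Separation.} Fix the frozen bonds, and hence the gates. Join the
center of each gate to the centers of its two cells. This gives a simple
closed curve, at distance at least $r/4$ from all cells outside the ring.
It separates the endpoints of $X=B\cap\Delta$ from those of
$Y=B\setminus\hat\Delta$, and it is covered by the gates and their chains.

Call a covering box \emph{tested} if it is an unforced gate or a chain box
in a cell of $B$. Condition on $X\subset\Gamma$, noting that $X$ is
disjoint from all supports. Each tested box has $K=0$ with probability at
least $\kappa/2$, by goodness and monotonicity or by (\ref{rsw}). By FKG,
all of them have $K=0$ with probability at least
$\theta=\prod_I(\kappa/2)^{6\ell_I+19}$.

Contract the occupied frozen bonds and delete the vacant ones. Let $S$
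consist of the resulting vertices that contain a crossing cluster of a
frozen chain box, or a site in the support of a forced gate. Then
$|S|\le\sum_I(k_{x_I}+48^2)$, where $x_I$ is the center of the gate of $I$.

An occupied path from $X$ to $Y$ in the contracted graph lifts to an
occupied lattice path of diameter at least $3r-1$. That path meets the
curve, hence some covering box $\Lambda(x,\rho)$, and it leaves
$\Lambda(x,2\rho)$. So it meets a crossing cluster of this box. If all
tested boxes have $K=0$, the box is untested and the path meets $S$.
Lemma~\ref{cut} now gives (\ref{split}) with
\[
 R=2\prod_IR_I,\qquad
 R_I=(2/\kappa)^{6\ell_I+19}\,q^{2(k_{x_I}+48^2)} .
\]

\emph{Moments.} Sum over the possible gates and apply Cauchy-Schwarz with
(\ref{tail}) and (\ref{mgf}). For a constant $C=C(q,s)$,
\[
 \E[R_I^s\mid\text{bonds outside the ring}]
 \le\sum_{\ell\ge0}2^\ell C^{\ell+1}
      (1-\kappa/2)^{\lfloor2^{\ell-1}\rfloor/2}<\infty .
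\]
H\"older's inequality over the at most 24 sides finishes the proof.
\end{proof}

\subsection{Summing over scales}

Put $\mathcal E(f)=\sum_e\E\Var_ef$.

\begin{proposition}\label{nash}
There is $D=L^{O(1)}$ such that $(\Var f)^2\le D\,\mathcal E(f)$ for all
$p\in(0,1)$ and all $f$ with values in $[0,1]$.
\end{proposition}

\begin{proof}
Let $p\le p_c$. We use (\ref{split}) with the smaller of the two values of
$R$. If $V\ge0$ depends only on bonds outside $B$, then
\begin{equation}\label{step}
 \E[V\Var_Bf]\le\E[VR\Var_{B\setminus\Delta}f]
               +\E[VR\Var_{B\cap\hat\Delta}f].
\end{equation}
The factor $VR$ depends only on bonds outside the new blocks, so the step
can be repeated.

Start with the whole torus and $V=1$. Go through the scales
$r_j=2^{-j}L$, $j=3,4,\dots$, as long as $r_j\ge64$. A block entering
scale $j$ lies in a square of side $14r_j$ and has at most 196 cells.
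Remove them one at a time by (\ref{step}) until nothing remains. Each
removal leaves a child $B\cap\hat\Delta$, which lies in a square of side
$7r_j=14r_{j+1}$ and enters the next scale. At the end,
\[
 \Var f\le\sum_B\E[V_B\Var_Bf].
\]
The sum has at most $196^{\log_2L}$ terms, and each final block $B$ has
boundedly many bonds. Each $V_B$ is a product of at most 196 factors $R$
per scale. The blocks are deterministic.

Fix a final block and a point $x$ in it. The rings belonging to its
factors of scale $j$ lie in $\Lambda(x,17r_j)$. Those of scales $j+6$ and
beyond thus lie in $\Lambda(x,17r_j/64)$. This box has diameter less than
$r_j$, so it misses one of the two rings of each factor of scale $j$.
Bound that factor by the $R$ of the missed ring.

Divide the factors into $6\cdot196=1176$ classes, according to $j$ modulo
6 and the position in the order of removal. Within a class the chosen
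rings are disjoint, so the conditional bound of Lemma~\ref{ring} can be
applied to one factor after another. H\"older's inequality over the
classes gives
\[
 \E V_B^2\le C_{2352}^{\,\log_2L}=L^{O(1)} .
\]

Comparison with independent bonds, for which the Efron-Stein inequality
holds, gives $\Var_Bf\le q^{|B|}\sum_{e\in B}\E_B\Var_ef$. Hence
\[
 \Var f\le\E\Bigl[V\sum_e\Var_ef\Bigr],\qquad
 V=\sum_Bq^{|B|}V_B,\qquad \E V^2=L^{O(1)} .
\]
Since $\sum_e\Var_ef\le M$, Cauchy-Schwarz yields
$(\Var f)^2\le M\,\E V^2\,\mathcal E(f)$.

Now let $p>p_c$, and let $\Gamma^*$ be the dual configuration. Euler's
formula on the torus reads
$N_c(\Gamma)-N_c(\Gamma^*)=N-|\Gamma|-1+\chi$ with $\chi\in\{0,1,2\}$.
Define $p^*<p_c$ by $pp^*=q(1-p)(1-p^*)$. The density of the law of
$\Gamma^*$ relative to $P_{p^*}$ then varies by a factor of at most $q^2$.
By comparison, $D$ increases by a factor of at most $q^4$.
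\end{proof}

\subsection{From equilibrium to the extreme starts}

Proposition~\ref{nash} is a weak Poincar\'e inequality, in the form used
by Liggett \cite{Liggett}. It controls only starting laws of bounded
density. Such bounds can be chained by annealing \cite{HMRW}. Ganguly and
Gheissari \cite{GG} combined them with monotonicity, through censoring,
to bound worst-case mixing for the low-temperature Ising model with plus
boundary. We use monotonicity in $p$ for the same purpose.

\begin{proof}[Proof of Theorem~\ref{mix}]
The heat-bath operator $H=M^{-1}\sum_e\E_e$ is self-adjoint, with
$0\le H\le1$. For $0\le f\le1$ put $v_t=\Var H^tf$. Since $1-H^2\ge1-H$,
\[
 v_t-v_{t+1}\ge\mathcal E(H^tf)/M\ge v_t^2/(DM),
\]
and so $v_t\le DM/t$. Apply this to half the density of a starting law
that is at most $2P_p$. After $t$ updates the law is within $\sqrt{DM/t}$
of $P_p$ in total variation.

Put $p_-=1/(4M)$ and $p_+=1-1/(4qM)$. The empty lattice has probability at
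least $3/4$ at $p_-$, and so does the full lattice at $p_+$. Suppose first
that $p_-\le p\le p_+$. Join $p_-$ to $p$ by a monotone sequence of
$n=O(M\log M)$ values whose successive odds differ by a factor of at most
$2^{1/M}$. Successive FK measures then differ pointwise by a factor of at
most 2.

Start from the empty lattice and make $t=\lceil64n^2M^3D\rceil$ updates at
each value. The errors add, so the final state $\Gamma^-$ has a law
within $1/(8M)$ of $P_p$. Construct $\Gamma^+$ in the same way, descending
from the full lattice at $p_+$ and using the same pairs $(e,U)$.

The update is increasing both in the configuration and in $p$. Every
chain run at the fixed value $p$ therefore ends between $\Gamma^-$ and
$\Gamma^+$. Also
\[
 \Pr(\Gamma^-\ne\Gamma^+)\le\E|\Gamma^+|-\E|\Gamma^-|\le1/4 .
\]

If $p<p_-$, all chains at $p$ lie below the chain at $p_-$ started from
the full lattice. After $nt$ updates the latter equals a stationary chain
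with probability at least $3/4$. It is thus empty with probability at
least $1/2$. The case $p>p_+$ is symmetric. Finally, $nt=L^{O(1)}$.
\end{proof}

\section{Results and Discussions}

We measure the estimates, marked with hats, by their worst errors:
\[
 \epsilon^c_{\rm MAX}=\max_b|\hat c_b/c_b-1|,\qquad
 \epsilon^Q_{\rm MAX}=\max_{0\le p\le1}|\hat Q(p)-Q(p)| .
\]
By (\ref{resum}), the first also bounds the relative error of the
partition function at every temperature.

\begin{theorem}\label{main}
Fix a real $q\in[1,4]$. Threshold summation has the following properties.
\begin{enumerate}
\item A sweep takes $N^{O(1)}$ operations on average and gives an exact
 sample of $P_p$ for every $p$.
\item $\langle W_b^2\rangle/\langle W_b\rangle^2\le N^{O(1)}$ for all
 $0\le b<M$.
\item Let $0\le Q\le1$ and $0<\epsilon,\delta<1/2$. After
 $N^{O(1)}\epsilon^{-2}\log(1/\delta)$ sweeps, with probability at least
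 $1-\delta$, the errors $\epsilon^c_{\rm MAX}$, $\epsilon^Q_{\rm MAX}$,
 and $\max_b|\hat Q_b-Q_b|$ are all at most $\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By Theorem~\ref{mix}, after $t$ updates the set of $p$ at which the two
arrays give different configurations has mean length at most
$2^{-\lfloor t/\tau\rfloor}$. Every threshold is one of the numbers
$0,1,U_i,U_i'$ with $i\le t$. If the arrays differ, that set contains an
interval between two distinct such numbers.

The variables $U_i$ and $U_i'$ have bounded densities, and
$U'-U=(q-1)U(1-U)/(1+(q-1)U)$. So the probability that two distinct
numbers in the list are within $\eta$ is $O(t^2\eta)$. By Markov's
inequality, the arrays differ with probability at most
\[
 O(t^2\eta)+2^{-\lfloor t/\tau\rfloor}/\eta .
\]
Taking $\eta=2^{-\lfloor t/\tau\rfloor/2}$ shows that a sweep needs
$O(\tau\log\tau)$ updates on average.

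2. Let $f$ be the indicator of $|\Gamma|\le b$, and put $F(p)=\E f$. Adding
a bond changes $f$ only if $|\Gamma|=b$, so
$\mathcal E(f)\le MP_p(|\Gamma|=b)$. By Proposition~\ref{nash},
\[
 P_p(|\Gamma|=b)\ge F^2(1-F)^2/(DM).
\]
The covariance of $f$ with the occupation of a bond is bounded in absolute
value by the variance of that occupation, which is at most
$p(1-\hat p)\le qp(1-p)$. Hence
$|F'|=|\operatorname{Cov}(f,|\Gamma|)|/(p(1-p))\le qM$. As $F$ runs from 1
to 0, (\ref{est}) gives
\begin{equation}\label{weight}
 \langle W_b\rangle\ge\frac1{qDM^2}\int_0^1F^2(1-F)^2\,dF
 =\frac1{30qDM^2}.
\end{equation}
The claim follows because $W_b^2\le W_b$.

3. The variable $W_b(Q(\Gamma_b)-Q_b)$ has mean zero, absolute value at
most 1, and variance at most $\langle W_b\rangle$. Apply Bernstein's
inequality to it and to $W_b$. For $n$ sweeps and $0<\eta<1$,
\[
 \Pr(|\hat Q_b-Q_b|>\eta)\le3\exp(-a_0n\eta^2\langle W_b\rangle),
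\]
where $a_0>0$ is an absolute constant and a zero denominator counts as
failure. The same holds for $Q^+$. Take $\eta=\epsilon/(8qM)$. By
(\ref{weight}), $n=O(DM^4\epsilon^{-2}\log(M/\delta))$ sweeps make all
$2M$ estimates accurate to $\eta$ with probability at least $1-\delta$.

Each ratio in (\ref{ratio}) then has relative error at most
$\epsilon/(8M)$, so $\epsilon^c_{\rm MAX}\le\epsilon/4$. The normalized
weights in (\ref{resum}) have relative error at most $2\epsilon/3$. Hence
$\epsilon^Q_{\rm MAX}\le\eta+2\epsilon/3\le\epsilon$.
\end{proof}

Threshold summation thus retains independent sweeps, the absence of
tuning, and the coverage of all temperatures in one run. Its total cost
is polynomial, whereas that of binary tree summation is exponential by
Proposition~\ref{slow}.

There are two further consequences. Accepting $\Gamma_b$ with probability
$W_b$ gives exact independent samples at any fixed number of bonds, in
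polynomial expected time by (\ref{est}) and (\ref{weight}). Also, Ullrich
\cite{Ullrich} showed that the Swendsen-Wang spectral gap is at least that
of a single-bond dynamics whose rates are within a factor $q$ of the
heat-bath rates. Theorem~\ref{mix} therefore gives polynomial mixing of
the Swendsen-Wang algorithm for the critical four-state Potts model, in
place of the bound $L^{O(\log L)}$ of \cite{GL1}.

Theorem~\ref{mix} cannot be extended to any $q>4$. The transition there is
discontinuous \cite{DGHMT}, and the critical heat-bath dynamics on the
torus needs time exponential in $L$ \cite{GL1}. The method remains exact
for all $q\ge1$ and in any dimension, but our cost bound does not cover
those cases. Unlike binary tree summation, it is not defined for $q<1$.
The exponents that the proof gives are very large, and we have made no
numerical tests. The improvement is an asymptotic one, and binary tree
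summation may well remain faster on small lattices.

\end{document}
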